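\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Alt}{\mathfrak{A}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}
\title{Sarkisov rigidity for towers of covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conic bundle over the plane with very general discriminant of degree $d\geq 54$ has no
unirational parametrisation which is a composition, of any length, of Galois covers and of
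maps of degree at most $(d-6)/24$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We show that the birational rigidity of a very general conic bundle persists through
arbitrarily long towers of covers:

\begin{theorem}\label{t_main} Fix an integer $n\geq 2$. Let $X\longrightarrow \PP^2$ be a
standard conic bundle whose discriminant is a very general curve of degree $d\geq 24n+6$.
Let
$$
Y=Y_m\dashrightarrow Y_{m-1}\dashrightarrow \dots\dashrightarrow Y_0=X
$$
be dominant rational maps of projective threefolds, each of which is either Galois or of
degree at most $n$.

If $Y$ is rationally connected then it is birational to the pullback of $X$ to a rational
surface $S\longrightarrow\PP^2$, and this conic bundle is birationally rigid. In particular
$Y$ is not rational.
\end{theorem}

Neither the length of the tower nor the orders of the Galois groups are bounded, so that
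the degree of $Y$ over $X$ is arbitrary.

The Sarkisov program \cite{HM13} describes the birational maps between Mori fibre spaces,
and one of its main purposes is to prove that varieties are not rational. There is no
such theory for maps of higher degree, and no rationally connected complex variety is
known not to be unirational. The expected examples are the following, see \cite{DJR26}:

\begin{conjecture}[Iskovskikh]\label{c_isk} A standard conic bundle over $\PP^2$ whose
discriminant is very general of sufficiently large degree is not unirational.
\end{conjecture}

We do not prove \eqref{c_isk}. What \eqref{t_main} leaves open is a parametrisation which,
however one factors it, has a factor that is not Galois and has degree greater than
$(d-6)/24$. As adjoining a radical is a Galois extension, we do get:

\begin{corollary}\label{c_radicals} Let $X\longrightarrow \PP^2$ be a standard conic bundle
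whose discriminant is very general of degree $d\geq 54$.

Then one cannot pass from $\CC(X)$ to a purely transcendental extension of $\CC$ by
successively adjoining radicals and roots of polynomials of degree at most $(d-6)/24$.
\end{corollary}

The closest earlier result is due to Diller, Ji and Riedl \cite{DJR26}; double sections
had been studied before by Koll\'ar \cite{Kollar17}. They prove that if $d\geq 18$ then $X$
has no rational multisection of degree two, and they point out that it is open whether $X$
has a unirational parametrisation of degree two. For $d\geq 54$ this is settled by the
case $m=1$ of \eqref{t_main}. Pukhlikov \cite{Pukhlikov20,Pukhlikov21} has excluded
rationally connected Galois covers, with abelian group in particular, of certain
birationally rigid Fano varieties. Lower bounds for the degree of a parametrisation of a
Fano hypersurface are proved in \cite{Kollar95,CL17,Schreieder21}. In the other direction
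$X$ is unirational if $d\leq 8$, and there are special unirational conic bundles with $d$
arbitrarily large; see the introduction to \cite{DJR26}.

A cover of $X$ has two parts, a cover of the base and a cover of the fibres. We control
the first part by its monodromy:

\begin{theorem}\label{t_monodromy} Let $X\longrightarrow \PP^2$ be a standard conic bundle
whose discriminant is very general of degree $d\geq 6r$, where $r\geq 5$.

If $S\longrightarrow\PP^2$ is a uniruled multisection of $X$ then the alternating group
$\Alt_r$ is a subquotient of its monodromy group.
\end{theorem}

Here is an outline of the proofs. For \eqref{t_monodromy} we degenerate the discriminant
so that $r$ of its sheets come together along a smooth sextic $\Gamma$. The rational curves
on $S$ break into trees. An outermost moving component of such a tree has to cross $\Gamma$
transversally at a point where nothing is attached. It follows that some sheet of $S$ is
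\'etale at the generic point of $\Gamma$, on the total space of the degeneration. This sheet
must split the singular conics over all $r$ sheets of the discriminant at once, and this
forces its residue field to have a large Galois group.

Suppose next that the fibres of a cover have positive genus. Restricting to a free rational
curve we get a fibred surface with a section. Freeness gives an upper bound for the height
of the section. On the other hand, over a point of the discriminant the section picks one
of the two components of the conic, whilst the canonical divisor cannot tell them apart.
The Hodge index theorem turns this into a lower bound for the height, and the two bounds
are incompatible, \eqref{t_genus}. Crucially, the only thing this uses about the
discriminant is that one of its components dominates a smooth plane curve of degree $d$. So
nothing is lost as we climb the tower.

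Several of the ingredients are familiar. The use of degeneration to constrain uniruled
covers goes back to \cite{Kollar95}. The count in \eqref{l_count} is the usual estimate for
a logarithmic normal sheaf, compare \cite{Chen04}. Bounding heights from below using the
Hodge index theorem and vertical divisors is a standard device in work on the Bogomolov
conjecture, see \cite{Zhang93}.

An example shows both that \eqref{t_monodromy} has the right order of growth and why its
proof cannot give \eqref{c_isk}. Project $\PP^2$ from a general point, and let
$T\longrightarrow\PP^1$ be the Galois closure of
$\tilde\Delta\longrightarrow\Delta\longrightarrow\PP^1$, where $\tilde\Delta$ parametrises
the components of the singular conics. The Galois group is a subgroup of
$(\ZZ/2)^d\rtimes\Sym_d$. Over $\CC(T)$ every singular conic above the generic line of the
pencil is split, so that there is a section by Tsen's theorem. Thus $X$ always has a ruled
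multisection, and $\Alt_{d+1}$ is not a subquotient of its monodromy group.

\section{Notation and conventions}

We work over $\CC$, unless another field is named. A dominant rational map between
varieties of the same dimension is \textit{Galois} if the extension of function fields is
Galois. Its \textit{monodromy group} is the Galois group of the Galois closure. A plane
curve is \textit{very general} if it has an equation whose coefficients are algebraically
independent over $\QQ$.

A \textit{standard conic bundle} is a flat morphism from a smooth projective threefold to a
smooth surface, of relative Picard number one, whose fibres are conics. Throughout
$X\longrightarrow\PP^2$ is a standard conic bundle with very general discriminant $\Delta$
of degree $d$, and $\alpha\in\Br(\CC(\PP^2))$ is the class of the generic fibre. Then
$\alpha$ is unramified away from $\Delta$ and its residue along $\Delta$ is a non-zero class
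$\eta\in H^1(\Delta,\ZZ/2)$, see \cite[\S 3]{AM72}. A \textit{multisection} is a projective
surface $S$ with a generically finite dominant morphism to $\PP^2$ such that the pullback
$\alpha_S$ is zero.

We use the basic properties of residues, for which see \cite{GS06}. We also use the
theorem of Witt that a conic $Q$ over a field $K$ is determined by its Brauer class, and
that this class generates the kernel of $\Br(K)\longrightarrow\Br(K(Q))$. We will need two
further results.

\begin{theorem}[{\cite{Sarkisov80,Sarkisov82}, \cite[\S 4]{Corti00}}]\label{t_sarkisov}
Every conic over the function field of a rational surface is the generic fibre of a
standard conic bundle $W\longrightarrow S$, whose discriminant $D$ is the ramification locus
of the Brauer class.

If $4K_S+D$ is pseudo-effective then $W\longrightarrow S$ is birationally rigid. In
particular $W$ is not rational.
\end{theorem}

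\begin{theorem}[\cite{Yasinsky17}]\label{t_jordan} Every finite group of birational
automorphisms of $\PP^2$ has a normal abelian subgroup of index at most $7200$.
\end{theorem}

\section{The monodromy of a multisection}

We start with an estimate which will be used in both halves of the proof.

\begin{definition}\label{d_good} Let $S$ be a smooth projective surface, let $\Gamma\subset
S$ be a smooth irreducible curve and let $\kappa$ be an algebraically closed field
containing $\CC$.

A non-constant morphism $\phi\colon\PP^1_\kappa\longrightarrow S_\kappa$ is \textbf{moving}
if the generic point of $\PP^1_\kappa$ lies over the generic point of $S$. A closed point
$x\in\PP^1_\kappa$ is \textbf{good} if it lies over the generic point of $\Gamma$ and it has
coefficient one in $\phi^*\Gamma$.
\end{definition}

\begin{lemma}\label{l_count} If $\phi$ is moving and $a=-\deg\phi^*K_S$ then $a\geq 2$ and
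the number of good points is at least
$$
\deg\phi^*\Gamma-2(a-2).
$$
\end{lemma}
\begin{proof} Let $\partial$ be a derivation of $\kappa$ over $\CC$. Given a coordinate $y$
on $\PP^1_\kappa$, extend $\partial$ by the rule $\partial y=0$. If $z$ and $w$ are local
coordinates on $S$, regarded as functions on $\PP^1_\kappa$, put
$$
J(dz\wedge dw)=(\partial z\cdot\partial_yw-\partial_yz\cdot\partial w)\,dy.
$$
A change of $y$ changes $\partial$ by a multiple of $\partial_y$, and so $J$ is a well-defined
global section of $\omega_{\PP^1}\otimes\phi^*\omega_S^{-1}$, a line bundle of degree $a-2$.
As $\phi$ is moving we may choose $\partial$ so that $J\neq 0$.

Suppose that $x$ has coefficient $e\geq 1$ in $\phi^*\Gamma$. Choose $y$ vanishing at $x$ and
choose $z$ to be an equation of $\Gamma$. Then $\partial z$ vanishes to order at least $e$ and
$\partial_yz$ to order $e-1$. Thus $J$ vanishes to order at least $e-1$. If $x$ lies over a
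closed point of $S$ then $w(x)\in\CC$, so that $\partial w$ vanishes at $x$ and $J$ vanishes
to order at least $e$. Hence if $x$ is not good then $J$ vanishes to order at least $e/2$,
and the result follows.
\end{proof}

Now fix $r\geq 5$ with $6r\leq d$. We construct a degeneration of $\Delta$. Let
$\Gamma=(H=0)$ be a smooth plane sextic, so that $\Gamma$ has genus $10$, and let
$k=\CC(\Gamma)$. Pick forms $F_0,\dots,F_r$, where $F_i$ has degree $d-6(r-i)$ and $H$ does
not divide $F_0$. Fix an affine chart which meets $\Gamma$, let $f_i\in k$ be the restriction
of $F_i$ and let
$$
P(W)=\sum_{i=0}^r f_iW^{r-i}\in k[W].
$$
If $i\geq 1$ then $F_i$ has degree at least six, so that we may prescribe $f_i$ to first
order at three general points of $\Gamma$. Writing $s$ for a local parameter, we arrange that
modulo $s^2$ the polynomial $P/f_0$ is
$$
W^r-s,\qquad (W^{r-1}-s)(W-1)\qquad\text{and}\qquad (W^2-s)\prod_{j=1}^{r-2}(W-j)
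$$
at these three points. The Galois group of $P$ then contains an $r$-cycle, an $(r-1)$-cycle
and a transposition, and so it is $\Sym_r$. Let $Z\longrightarrow\Gamma$ be the cover of
smooth projective curves with $\CC(Z)=k[W]/(P)$.

Let $\Omega=\bigcup_e\CC((t^{1/e}))$ be the field of Puiseux series. Let
$\Delta_\Omega\subset\PP^2_\Omega$ be the curve with equation
$$
F=\sum_{i=0}^r t^iH^{r-i}F_i+t^{r+1}F',
$$
where $F'$ is a complex form of degree $d$ whose coefficients are algebraically independent
over the field generated by the coefficients of $H,F_0,\dots,F_r$. The coefficients of $F$
are then algebraically independent over $\QQ$. In particular $\Delta_\Omega$ is smooth.

We write $K=\CC((\tau))\subset\Omega$, where $\tau$ is a root of $t$, and we allow ourselves
to replace $\tau$ by a further root. Let $A$ be the local ring of $\PP^2_{\CC[[\tau]]}$ at the
generic point of the curve $\Gamma$ in the special fibre. It is regular of dimension two, with
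residue field $k$ and parameters $\tau$ and $z$, where $z$ is the affine equation of $\Gamma$
given by $H$.

Put $W=z/t$. Then $A[W]/(\tau)=k[W]$, and $F/t^r\in A[W]$ reduces to $P$. Therefore the
localisation of $A[W]/(F/t^r)$ at $(\tau)$ is a discrete valuation ring $R$, with uniformiser
$\tau$, fraction field $K(\Delta_K)$ and residue field $\CC(Z)$. The homomorphism
$A\longrightarrow R$ is local and its kernel is $(F)$.

Any class in $H^1(\Delta_\Omega,\ZZ/2)$ is given by the square root of a rational function.
After enlarging $K$ and multiplying by a constant, this function is a unit of $R$. Reducing it
modulo $\tau$ defines a homomorphism
$$
\operatorname{sp}\colon H^1(\Delta_\Omega,\ZZ/2)\longrightarrow \CC(Z)^*/\CC(Z)^{*2}.
$$

\begin{lemma}\label{l_choice} There is an isomorphism of fields $\CC\simeq\Omega$ which
takes $\Delta$ to $\Delta_\Omega$ and takes $\eta$ to a class $\eta_\Omega$ such that
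$\operatorname{sp}(\eta_\Omega)$ is not in the image of $k^*$.
\end{lemma}
\begin{proof} Let $N\subset H^1(\Delta_\Omega,\ZZ/2)$ be the subgroup of those classes whose
specialisation is in the image of $k^*$. We first check that $N$ is a proper subgroup.

As $Z$ has positive genus, it is the normalisation of a component of the stable reduction
of $\Delta_\Omega$. Every \'etale double cover of $Z$ is induced by one of this nodal curve,
which in turn lifts to $\Delta_\Omega$. Thus the image of $\operatorname{sp}$ contains
$H^1(Z,\ZZ/2)$. Let $b$ be the number of points of $\Gamma$ over which every ramification index
of $Z$ is even. If the square root of an element of $k^*$ becomes unramified over $Z$, then
this element has even order away from these $b$ points. Modulo squares, such elements form
a vector space of dimension at most $20+b$. But
$$
2g(Z)-2\geq 18r+br/2,
$$
by Riemann--Hurwitz, so that $2g(Z)>20+b$. Hence $N$ is a proper subgroup.

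Both $\CC$ and $\Omega$ are algebraically closed fields with the cardinality of the continuum,
and the equations of both curves have algebraically independent coefficients. So there is
an isomorphism which takes $\Delta$ to $\Delta_\Omega$. We are free to compose it with an
automorphism of $\CC$ which fixes the coefficients of $\Delta$. Such automorphisms realise the
whole monodromy action of the family of smooth plane curves on $H^1(\Delta,\ZZ/2)$.

This action is irreducible. Indeed the vanishing cycles span and they are conjugate up to
sign, \cite[Chapters 2 and 3]{Voisin03}. As the intersection form is non-degenerate, the
Picard--Lefschetz formula implies that a non-zero invariant subspace contains one vanishing
cycle, and therefore all of them. Thus the orbit of $\eta$ spans, and so some element of this
orbit is taken to a class outside $N$.
\end{proof}

\begin{lemma}\label{l_etale} Let $S\longrightarrow\PP^2_\Omega$ be a generically finite
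dominant morphism from a uniruled surface.

If $K$ is sufficiently large then there is an embedding of $K(S)$, over $K(\PP^2)$, into the
fraction field of the strict henselisation $A^{\mathrm{sh}}$.
\end{lemma}
\begin{proof} A uniruled surface in characteristic zero is birationally ruled. So we may
assume that $S$ is defined over $K$ and that $K(S)=L(y)$, where $L$ is the function field of a
curve over $K$. We get a non-constant morphism $\PP^1_L\longrightarrow\PP^2_L$.

The special fibre of $\PP^2_{\CC[[\tau]]}$ defines a valuation of $K(\PP^2)$. Extend it to a
valuation $v$ of $\bar L(y)$. Given a finite extension of $L$, let $\OO$ be the valuation ring of
the restriction of $v$. This is a discrete valuation ring, whose residue field has
transcendence degree at most one over $\CC$. If the extension is large enough then our
morphism extends to a stable map
$$
\phi\colon\mathcal{C}\longrightarrow\PP^2_{\OO}
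$$
of genus zero without marked points, see \cite{FP97}. The centre of $v$ on $\mathcal{C}$ lies
over the generic point of $\PP^2_\CC$. Comparing transcendence degrees, we see that this
centre is the generic point of a component of the special fibre and that this component is
not contracted.

Replace $\OO$ by the completion of its strict henselisation. Replacing $\tau$ by a root we may
assume that $\OO=\kappa[[\tau]]$, where $\kappa$ is algebraically closed of transcendence degree
one over $\CC$. The special fibre of $\mathcal{C}$ is a tree of rational curves, and at least one
of them is moving.

Pick a moving component $C$ as far as possible in this tree from some fixed moving
component. Then there is at most one point of $C$ which leads to another moving component. If
$\phi$ has degree $e$ on $C$ then \eqref{l_count} implies that $C$ has at least
$$
6e-2(3e-2)=4
$$
good points. So there is a good point $x$ which does not lead to a moving component.

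Suppose that $x$ is a node. By stability the part of the tree beyond $x$ contains a component
which is not contracted. Let $C'$ be such a component, as close as possible to $x$. Then
$\phi(C')$ contains $\phi(x)$, which lies over the generic point of $\Gamma$. As $C'$ is not
moving it follows that $\phi(C')=\Gamma_\kappa$. This is absurd, as $\Gamma$ is not rational.

Thus $\mathcal{C}$ is smooth over $\OO$ at $x$. As $x$ is good, the completed local ring $\hat B$
of $\mathcal{C}$ at $x$ is regular with parameters $\tau$ and $z$. The homomorphism
$A\longrightarrow\hat B$ is local and $\kappa$ is an algebraic closure of $k$. Hence $\hat B$ is
the completion of $A^{\mathrm{sh}}$. By construction $K(S)$ embeds in $\Frac\hat B$ over
$K(\PP^2)$.

It remains to note that $\Frac A^{\mathrm{sh}}$ is algebraically closed in $\Frac\hat B$. Indeed
$A^{\mathrm{sh}}$ is excellent and henselian, so that its normalisation in any finite extension
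is a local ring whose completion is a domain.
\end{proof}

\begin{proof}[Proof of \eqref{t_monodromy}] Let $G$ be the monodromy group, and suppose that
$\Alt_r$ is not a subquotient of $G$. Transport everything to $\Omega$ using \eqref{l_choice}.
Pick $K$ so large that
\begin{itemize}
\item $\alpha$ and $S$ are defined over $K$ and $\alpha$ is zero over $K(S)$,
\item the Galois closure of $K(S)/K(\PP^2)$ has group $G$,
\item the residue of $\alpha$ along $\Delta_K$ is represented by a unit $u\in R$, and
\item the conclusion of \eqref{l_etale} holds.
\end{itemize}

Let $A^h$ be the henselisation of $A$. The extension $\Frac A^{\mathrm{sh}}/\Frac A^h$ is Galois,
with group $\Gal(\bar k/k)$. The conjugates of $K(S)$ generate a finite Galois subextension,
whose group is a subquotient of $G$. It is the fraction field of a finite \'etale local
$A^h$-algebra $A'$, with residue field $k'$ say. Thus $\alpha$ is zero over $\Frac A'$ and $\Alt_r$
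is not a subquotient of $\Gal(k'/k)$.

The Galois group of $P$ over $k'$ is a normal subgroup of $\Sym_r$, and the quotient is a
quotient of $\Gal(k'/k)$. So this subgroup contains $\Alt_r$. It follows that $P$ is irreducible
over $k'$, that is, $\CC(Z)\otimes_kk'$ is a field. Hence
$$
R'=R^h\otimes_{A^h}A'
$$
is a discrete valuation ring with residue field $\CC(Z)\otimes_kk'$.

The kernel $\mathfrak{p}$ of $A'\longrightarrow R'$ lies over $(F)\subset A$. As $A'$ is a limit of
\'etale $A$-algebras, $\mathfrak{p}$ has height one and it is unramified over $(F)$. The residue of
$\alpha$ at $\mathfrak{p}$ is therefore the class of $u$. Since $\alpha$ is zero over $\Frac A'$, the
unit $u$ is a square in $\Frac R'$, and so its reduction $\bar u\in\CC(Z)$ is a square in
$\CC(Z)\otimes_kk'$.

But this field is Galois over $\CC(Z)$ with group $\Gal(k'/k)$, so that each of its quadratic
subextensions is induced by a quadratic extension of $k$. Hence
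$\operatorname{sp}(\eta_\Omega)$, which is the class of $\bar u$, is in the image of $k^*$. This
contradicts \eqref{l_choice}.
\end{proof}

\section{Covers with connected fibres}

In this section $S$ is a smooth projective rational surface and $\Gamma\subset S$ is an
irreducible curve whose normalisation dominates $\Delta$. We assume that $d\geq 4$.

\begin{lemma}\label{l_pseudo} $K_S+\frac 3d\Gamma$ is pseudo-effective.
\end{lemma}
\begin{proof} The geometric genus of $\Gamma$ is at least $(d-1)(d-2)/2$, and its gonality is at
least the gonality of $\Delta$, which is $d-1$. Blowing up, we may assume that $\Gamma$ is smooth.

Suppose that the result is false and run the $(K_S+\frac 3d\Gamma)$-MMP. As $\Gamma$ is not
rational it is never contracted, and so every step contracts a $-1$-curve. Either we end with
$\PP^2$, and the image of $\Gamma$ has degree less than $d$, or we end with a $\PP^1$-bundle, and the
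image of $\Gamma$ has degree less than $2d/3$ over the base. The first case contradicts the bound
on the genus and the second contradicts the bound on the gonality.
\end{proof}

\begin{theorem}\label{t_genus} Suppose that $n\geq 2$ and $d\geq 24n+6$. Let $Q$ be a conic over
$\CC(S)$ whose Brauer class is ramified along $\Gamma$. Let $Y$ be a rationally connected
threefold whose function field is a finite extension of the function field of $Q$, which is
either Galois or of degree at most $n$.

If $\CC(S)$ is algebraically closed in $\CC(Y)$ then the generic fibre of $Y\dashrightarrow S$ has
genus zero.
\end{theorem}

For the rest of this section we assume the hypotheses of \eqref{t_genus} and we suppose that
the generic fibre has genus $g\geq 1$. Let $\nu$ be its degree over $Q$.

We first choose models. Let $\mathcal{Y}$ be the minimal regular model of the generic fibre over
the discrete valuation ring $\OO_{S,\Gamma}$. We may assume that $Y$ is smooth and projective and
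that $Y\longrightarrow S$ is a morphism which restricts to $\mathcal{Y}$. Finitely many divisors of
$Y$ are contracted to points of $S$, and the corresponding valuations restrict to divisorial
valuations of $\CC(S)$. Keeping $Y$ fixed, we blow up $S$ until their centres are curves and
$\Gamma$ is smooth. Then $Y\dashrightarrow S$ is a flat morphism on an open subset $Y^\circ$ whose
complement has codimension at least two.

Let $U$ be an irreducible component of the space of very free morphisms from $\PP^1$ to $Y$, see
\cite[II.3 and IV.3]{Kollar96}. Let $\kappa$ be an algebraic closure of $\CC(U)$, let
$B=\PP^1_\kappa$ and let $\psi\colon B\longrightarrow Y_\kappa$ be the generic morphism. Since
$\PP^1\times U\longrightarrow Y$ is smooth, every point of $B$ lies over a point of $Y$ of
codimension at most one. In particular there is an induced morphism $\phi\colon B\longrightarrow
S_\kappa$, and it is moving. Put $a=-\deg\phi^*K_S$ and let $\gamma$ be the number of good points of
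$\phi$. By \eqref{l_pseudo} we have $\deg\phi^*\Gamma\geq da/3$, and so \eqref{l_count} implies that
\begin{equation}\label{e_good}
\gamma\geq (d/3-2)a\geq 8na>0. \tag{$*$}
\end{equation}

Let $\Sigma\longrightarrow B$ be the relatively minimal smooth projective surface whose generic
fibre is the pullback of the generic fibre of $Y$. The morphism $\psi$ defines a section
$C\subset\Sigma$. Let $\omega=K_{\Sigma/B}$, so that $C^2=-\omega\cdot C$. Recall that $\omega$ is
nef. If $g\geq 2$ this is Arakelov's theorem, and if $g=1$ then $\omega$ is numerically equivalent
to $e(\Sigma)/12$ times a fibre, where the Euler number $e(\Sigma)$ is at least the number of
singular fibres; see \cite{Arakelov71} and \cite[III.18 and V.12]{BHPV04}.

If $x$ is a good point then $\OO_{S,\Gamma}\longrightarrow\OO_{B,x}$ is an extension of discrete
valuation rings with ramification index one. Base change along it preserves both regularity and
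the nefness of the canonical divisor. So the restriction of $\Sigma$ to $\OO_{B,x}$ is the base
change of $\mathcal{Y}$.

\begin{lemma}\label{l_upper} $\omega\cdot C\leq a-2$.
\end{lemma}
\begin{proof} The fibre product $Y^\circ\times_SB$ is flat and Gorenstein over $B$, with smooth
generic fibre, and its relative dualising sheaf is the pullback of $\omega_{Y^\circ/S}$. Let
$\Sigma'$ be its normalisation and let $\mathcal{L}$ be the pullback of $\omega_{Y^\circ/S}$ to
$\Sigma'$. As the conductor is effective, $\omega_{\Sigma'/B}\subset\mathcal{L}$.

Locally over $B$, a section of $l\omega$ on $\Sigma$ is a pluricanonical form which is regular on
every normal birational model, and so it defines a section of $\mathcal{L}^{\otimes l}$. If $l$ is
sufficiently divisible then such sections generate $\OO_\Sigma(l\omega)$. Now $C$ lifts to a section of
$\Sigma'$. Restricting to this section and taking degrees gives
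$$
\omega\cdot C\leq\deg\psi^*K_Y-\deg\phi^*K_S\leq -2+a,
$$
since $\psi$ is free.
\end{proof}

\begin{lemma}\label{l_lower} $\omega\cdot C\geq \gamma/8n$.
\end{lemma}
\begin{proof} As the class of $Q$ is ramified along $\Gamma$, it has a regular model $\mathcal{Q}$ over
$\OO_{S,\Gamma}$ of the form
$$
x_0^2-\epsilon x_1^2=\varpi x_2^2,
$$
where $\varpi$ is a uniformiser and $\epsilon$ is a unit which is not a square in $\CC(\Gamma)$. The
special fibre is a pair of conjugate lines. Let $\hat{\mathcal{Y}}\longrightarrow\mathcal{Y}$ be a
sequence of blow ups of closed points which resolves the map to $\mathcal{Q}$. Let
$\hat\Sigma\longrightarrow\Sigma$ be the base change of this morphism over each good point, and an
isomorphism elsewhere. We use the same letter for a divisor on $\Sigma$ and for its pullback. Note
that $C$ avoids the centres of the blow ups, as they lie over points of $Y$ of codimension two.

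Let $x$ be a good point. The base change of $\mathcal{Q}$ to $\OO_{B,x}$ is regular, and its special
fibre is the union of two $-1$-curves $L$ and $L'$. The image of $C$ is a section, so that it meets
just one of them, $L$ say. Let $V_x$ be the pullback of $L-L'$ to $\hat\Sigma$, and let $V$ be the sum
of the $V_x$ over all good points. Then $V$ is vertical, and
$$
V\cdot C=\gamma\qquad\text{and}\qquad V^2=-4\nu\gamma.
$$
Say that a divisor $M$ on $\Sigma$ is \textit{symmetric} if over each good point its class is the base
change of a divisor class on $\mathcal{Y}$. In this case $V\cdot M=0$. Indeed the pushforward to
$\mathcal{Q}$ of a divisor on $\hat{\mathcal{Y}}$ has the same degree on the two conjugate lines. In
particular $V\cdot\omega=0$.

By the Hodge index theorem the intersection form is negative semi-definite on the divisors which
have degree zero on the generic fibre. So if $D$ is a $\QQ$-divisor of degree zero on the generic
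fibre and $V\cdot D=\gamma$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{e_hodge}
-D^2\geq\frac{\gamma}{4\nu}. \tag{$**$}
\end{equation}
We distinguish three cases.

First suppose that $\nu\leq n$ and $g\geq 2$. Let $D=C-\omega/(2g-2)$. As $\omega$ is nef,
$$
-D^2\leq \omega\cdot C+\frac{\omega\cdot C}{g-1}\leq 2\,\omega\cdot C,
$$
and we are done by \eqref{e_hodge}.

Next suppose that $g=1$. If $\mathcal{Y}$ were smooth then its special fibre would be geometrically
integral, so that $\epsilon$ would not be a square in its function field. The class of $Q$ would then
be ramified along the special fibre. But this class is zero over $\CC(Y)$. Thus the fibre of $\Sigma$
over every good point is singular and
$$
\omega\cdot C=\frac{e(\Sigma)}{12}\geq\frac{\gamma}{12}\geq\frac{\gamma}{8n}.
$$

Finally suppose that the extension is Galois, with group $G$ of order $\nu$. Then $G$ acts on the
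minimal models $\mathcal{Y}$ and $\Sigma$. Let $E\subset\Sigma$ be the closure of the reduced ramification
divisor of the generic fibre and let $M=\omega+E$. Then $M$ is $G$-invariant and symmetric. If $E_i$
is a component of $E$ then $(\omega+E_i)\cdot E_i\geq 0$, by adjunction and Riemann--Hurwitz. As
$\omega$ is nef it follows that $M$ is nef.

If the cover of $Q$ has $b$ geometric branch points then $M$ has degree $\mu=\nu(b-2)$ on the generic
fibre. Now $b\geq 3$, as $g\geq 1$, and $b$ is even, as $Q$ has no divisor of odd degree. Hence
$\mu\geq 2\nu$.

Let
$$
\bar C=\frac 1\nu\sum_{\sigma\in G}\sigma C.
$$
The generic point of $C$ lies over the generic point of $Y$. So the sections $\sigma C$ are distinct and
$C$ is not a component of $E$. These sections all avoid the centres of the blow ups, and they have the
same image in the conic, so that $V\cdot\bar C=\gamma$.

If $\sigma\neq 1$, let $E_\sigma$ be the sum of those components of $E$ which $\sigma$ fixes pointwise.
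The scheme $C\cap E_\sigma$ is contained in $C\cap\sigma C$, and $\sum E_\sigma\geq E$. Therefore
$$
\nu\bar C^2=C^2+\sum_{\sigma\neq 1}C\cdot\sigma C\geq-\omega\cdot C+E\cdot C.
$$
Let $D=\bar C-M/\mu$. As $M$ is nef and $M\cdot\bar C=M\cdot C$,
$$
-D^2\leq-\bar C^2+\frac{2M\cdot C}{\mu}
\leq\frac{(\omega-E)\cdot C+(\omega+E)\cdot C}{\nu}=\frac{2\,\omega\cdot C}{\nu}.
$$
The order of $G$ cancels in \eqref{e_hodge}, and we get $\omega\cdot C\geq\gamma/8$.
\end{proof}

\begin{proof}[Proof of \eqref{t_genus}] If $g\geq 1$ then \eqref{l_lower} and \eqref{e_good} imply
that $\omega\cdot C\geq a$. This contradicts \eqref{l_upper}.
\end{proof}

\section{Proof of \eqref{t_main}}

\begin{lemma}\label{l_ramified} Let $S\longrightarrow\PP^2$ be a generically finite dominant morphism
from a smooth projective rational surface.

If $\alpha_S\neq 0$ then $\alpha_S$ is ramified along a curve which dominates $\Delta$.
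\end{lemma}
\begin{proof} As $\Br(S)=0$, the class $\alpha_S$ is ramified along some curve $\Gamma$. If the image of
$\Gamma$ is a curve then this curve must be $\Delta$. Suppose that the image is a point $p$. Since $\eta$ is
an \'etale cover, $\alpha$ has no residues on the henselisation of $\PP^2$ at $p$, and so by purity it is
zero there. This ring embeds in the henselisation of $\OO_{S,\Gamma}$, and so $\alpha_S$ is unramified
along $\Gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of \eqref{t_main}] Let $S_i\longrightarrow\PP^2$ be a smooth projective surface
whose function field is the algebraic closure of $\CC(\PP^2)$ in $\CC(Y_i)$, where $S_0=\PP^2$. As they
are dominated by $Y$, every $Y_i$ is rationally connected and every $S_i$ is rational.

The fields $\CC(Y_{i-1})$ and $\CC(S_i)$ are linearly disjoint over $\CC(S_{i-1})$. So if
$Y_i\dashrightarrow Y_{i-1}$ has degree at most $n$ then so does $S_i\dashrightarrow S_{i-1}$. If
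$Y_i\dashrightarrow Y_{i-1}$ is Galois then its group preserves $\CC(S_i)$, with fixed field
$\CC(S_{i-1})$. Thus the monodromy group $G_i$ of $S_i\dashrightarrow S_{i-1}$ is either a subgroup of
$\Sym_n$ or a finite group of birational automorphisms of $\PP^2$.

Let $r=4n+1$. Then $6r\leq d$, $r>n$ and $|\Alt_r|>7200$. By \eqref{t_jordan} the simple group $\Alt_r$
is not a subquotient of any $G_i$. The monodromy group of $S_m\longrightarrow\PP^2$ has a normal series,
each of whose factors embeds in a product of copies of some $G_i$. So $\Alt_r$ is not a subquotient of
this group either, and \eqref{t_monodromy} implies that $\alpha_{S_m}\neq 0$. Hence $\alpha_{S_i}\neq 0$ for
every $i$. By \eqref{l_ramified} this class is ramified along a curve $\Gamma_i$ which dominates $\Delta$.

Let $Q_i$ be the conic over $\CC(S_i)$ with class $\alpha_{S_i}$. We prove by induction that $\CC(Y_i)$ is
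isomorphic over $\CC(S_i)$ to the function field of $Q_i$. This is clear if $i=0$. Suppose that it holds
for $i-1$. Then the compositum of $\CC(Y_{i-1})$ and $\CC(S_i)$ is the function field of $Q_i$, and over this
field $\CC(Y_i)$ is either Galois or of degree at most $n$. By \eqref{t_genus} the generic fibre of
$Y_i\dashrightarrow S_i$ is a conic. The non-zero class $\alpha_{S_i}$ vanishes over its function field, and
so by Witt's theorem this conic is isomorphic to $Q_i$.

Thus $Y$ is birational to the pullback of $X$ to $S_m$. Let $W\longrightarrow S$ be a standard conic bundle
with generic fibre $Q_m$. Its discriminant $D$ contains the strict transform $\Gamma$ of $\Gamma_m$, as this
curve is not rational. Since $d\geq 12$, \eqref{l_pseudo} implies that $4K_S+D$ is pseudo-effective. Now
apply \eqref{t_sarkisov}.
\end{proof}

\begin{proof}[Proof of \eqref{c_radicals}] Apply \eqref{t_main} with $n=\lfloor (d-6)/24\rfloor$.
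\end{proof}

\end{document}
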